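# The stable norm of a Brownian surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lengths of the cycles of a uniform bipartite quadrangulation of genus $g\ge 1$ with $n$ faces define a norm on the first homology group of the surface. We show that this norm, once rescaled, converges to the stable norm of the Brownian surface of genus $g$, and that the limiting unit ball is almost surely a polytope. We compute the mean volume of the dual ball in every genus. For the Brownian torus, the unit ball is a polygon with exactly $12$ vertices on average. We find the mean distribution of the lengths of the corresponding closed geodesics, and deduce that the systole is smaller than $u$ with probability equivalent to $2\sqrt{2/\pi}\,u^2$ as $u\to0$.

Our approach is to cut the surface along geodesics into planar pieces. For the torus, a single piece suffices, and it is a sphere slit along one geodesic.

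## 1. Introduction

### 1.1 Context

**Brownian surfaces.** Rescaled uniform plane quadrangulations converge to the Brownian sphere [LG13, Mie13]. Bettinelli and Miermont [BM22] extended this to all compact orientable surfaces. They cut a map along geodesics into finitely many planar pieces, compare these with the Brownian plane and half-plane, and use the fact that gluing along geodesics keeps distances under control. Here we use this idea to study the feature that distinguishes positive genus from the sphere, namely the lengths of noncontractible cycles.

**Noncontractible cycles in random maps.** The topological results of [Bet12] imply that the shortest noncontractible cycle has length of order $n^{1/4}$. On the torus, Guitter [Gui10] computed the limiting law of the shortest noncontractible loop *through a uniformly chosen vertex*. The base point is essential in that computation, because the usual encodings record distances from a vertex. Closed geodesics without a base point appear as the tight boundaries of Bouttier, Guitter and Miermont [BGM22]. For hyperbolic surfaces with many cusps, tight geodesics were studied in large genus by Budd and Lions [BL25]. These works do not describe how the lengths of different homology classes fit together on a given surface.

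**Stable norms.** This information is recorded by the stable norm. Its unit ball is the limit shape of large metric balls in the homology cover [Bur92], and the basic problem is to decide whether this shape is strictly convex or has flat pieces. It is strictly convex for Riemannian tori [Ban88], and it has flat pieces for Riemannian surfaces of higher genus [Mas97]. For a map it is a polytope (see [Sch93] for the torus), but the number of vertices is unbounded as the size grows. To our knowledge, nothing was known about the shape for large random maps or for Brownian surfaces. We settle this question.

### 1.2 Generalities and terminology

**Quadrangulations.** Let $\mathbf Q_n^{[g]}$ be the set of rooted bipartite quadrangulations of genus $g$ with $n$ faces. They have $n+2-2g$ vertices, and by [BC86]
$$|\mathbf Q_n^{[g]}|\sim t_g\,n^{5(g-1)/2}\,12^n,\qquad t_0=\frac2{\sqrt\pi},\quad t_1=\frac1{24}.\tag{1.1}$$
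Let $Q_n$ be uniform in $\mathbf Q_n^{[g]}$ and set $\kappa_n=(8n/9)^{1/4}$. The *Brownian surface* $\mathsf S_g$ is the limit in distribution of $Q_n$ with distances divided by $\kappa_n$. We write $\Delta$ for the distance between two independent uniform points of the Brownian sphere $\mathsf S_0$.

**Stable norm.** Let $X$ be a closed surface with a geodesic metric, or a map. In the latter case curves follow the edges, and homology is that of the surface. Write $|c|$ for the length of a closed curve $c$ and $[c]$ for its class. Set
$$B(X)=\overline{\mathrm{conv}}\Big\{\frac{[c]}{|c|}\Big\}\subset H_1(X,\mathbb R),\qquad B^*(X)=\big\{\omega\in H^1(X,\mathbb R):\ \omega(c)\le |c|\text{ for all }c\big\}.$$
These sets are polar to each other. The *stable norm* $\|\cdot\|$ is the norm with unit ball $B(X)$. Volume on $H^1(X,\mathbb R)$ is normalized so that the integer lattice has covolume $1$.

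A primitive integer class $\gamma$ is *extremal* if $\gamma/\|\gamma\|$ is a vertex of $B(X)$. The classes $\gamma$ and $-\gamma$ are counted separately. The *systole* $\mathrm{sys}(X)$ is the length of a shortest noncontractible closed curve.

### 1.3 Main results

**Theorem 1.1.** *Let $g\ge1$. Almost surely, $B(\mathsf S_g)$ is the convex hull of finitely many points $[c]/|c|$. Moreover, $Q_n$ and $\mathsf S_g$ can be coupled so that, almost surely, for suitable isomorphisms $H_1(Q_n,\mathbb Z)\simeq H_1(\mathsf S_g,\mathbb Z)$, we have $\kappa_nB(Q_n)\to B(\mathsf S_g)$ for the Hausdorff metric.*

The complexity of the polytope can be computed in genus one.

**Theorem 1.2.** *For every bounded continuous function $F$,*
$$\mathbb E\Big[\sum_{\gamma\text{ extremal in }\mathsf S_1}F(\|\gamma\|)\Big]=8\sqrt{\frac2\pi}\int_0^\infty u\,\mathbb P(\Delta>u)\,F(u)\,\mathrm du .\tag{1.2}$$
*In particular, the polygon $B(\mathsf S_1)$ has $12$ vertices on average. The mean number of vertices of $B(Q_n)$ also tends to $12$.*

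**Corollary 1.3.** *We have $\mathbb P(\mathrm{sys}(\mathsf S_1)\le u)\le 2\sqrt{2/\pi}\,u^2$ for all $u>0$, and the two sides are equivalent as $u\to0$.*

In arbitrary genus, we obtain the mean size of the dual ball.

**Theorem 1.4.** *For every $g\ge1$,*
$$\mathbb E\big[\mathrm{Vol}\,B^*(\mathsf S_g)\big]=\frac{2}{\sqrt\pi\;g!\;t_g\,(8\sqrt2)^g}.$$

**Method of proof.** For Theorem 1.1, we transport a consequence of the strong confluence of geodesics [MQ20] from the sphere to $\mathsf S_g$, through the pieces of [BM22].

For Theorem 1.2, we replace their decomposition, which depends on a base point, by one that depends on a homology class. We cut the torus along a shortest cycle in that class, and then along one more geodesic. What remains is a disk with two geodesic sides, and zipping these sides together gives a sphere with two marked points. This is an exact bijection (Proposition 3.1). We then show that, with high probability, the disk is too wide to contain a competing path, which forces the class to be extremal.

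Several tools are borrowed. Disks with two geodesic sides and their unrolling from annuli belong to the slice theory of Bouttier and Guitter [BG08, BG14]. Leftmost geodesics and Busemann functions in covers are used in this way in [BGM22]. Counting curves by cutting along them and summing over twists is Mirzakhani's idea [Mir07]. Theorem 1.4 rests on the bijection of [CMS09], applied to multivalued labels. The description of integer points of dual balls by orientations is close to that of [CD16].

### 1.4 Perspectives

We do not obtain the full law of the systole, which requires joint information on crossing cycles. Nor do we compute the mean number of vertices of $B(\mathsf S_g)$ for $g\ge2$. Both questions remain open.

### 1.5 Organization of the paper

Theorem 1.1 is proved in Section 2. Section 3 presents the bijection between tori and spheres. Section 4 passes to the limit and proves Theorem 1.2 and Corollary 1.3. Section 5 proves Theorem 1.4. The second moment of $\Delta$ is computed in Appendix A.

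## 2. Convergence and polyhedrality

### 2.1 Inputs on Brownian surfaces

We use the following results from [BM22, Theorem 1.1, Proposition 1.2, Sections 3 and 5].

**(S1)** The rescaled map $Q_n$ converges in distribution to $\mathsf S_g$ for the Gromov–Hausdorff–Prokhorov topology. The limit is a geodesic space homeomorphic to the closed orientable surface of genus $g$.

**(S2)** For $g\ge1$, the space $\mathsf S_g$ is a metric quotient of finitely many compact geodesic spaces, called quadrilaterals, each with four geodesic sides. Each piece carries a $1$-Lipschitz label function, which is monotone with unit speed along each side. The gluing identifies finitely many pairs of segments of sides and preserves labels.

**(S3)** After cutting each piece of [BM22] into two halves, the law of each piece given its width is absolutely continuous with respect to that of the *free* quadrilateral. The free quadrilateral maps to the Brownian plane by a map that is a local isometry except at its four corners.

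We also use the following consequence of [MQ20, Theorem 1.1].

**(S4)** Almost surely, for every geodesic $\eta$ of the Brownian sphere, all geodesics uniformly close enough to $\eta$ pass through its midpoint.

### 2.2 Convergence of the norms

By Skorokhod's theorem, we assume that the convergence in (S1) is almost sure. Let $r>0$ be such that every closed curve of $\mathsf S_g$ with length at most $r$ is null-homologous.

**Lemma 2.1.** *For large $n$, there are isomorphisms $\phi_n:H_1(Q_n,\mathbb Z)\to H_1(\mathsf S_g,\mathbb Z)$ and numbers $\eta_n\to0$ with the following property. For each nonzero class $h$, the ratio between the minimal rescaled length of a closed curve of class $h$ and the minimal length of a closed curve of class $\phi_n(h)$ lies in $[1-\eta_n,1+\eta_n]$.*

*Proof.* The argument is classical; see [SW01]. View $Q_n$ as a rescaled metric graph, and take a correspondence with $\mathsf S_g$ of distortion $\varepsilon_n\to0$. Let $\delta=r/10$.

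Cut a closed curve of $Q_n$ into arcs of length at most $\delta$, and join corresponding points of $\mathsf S_g$ by geodesics. Adding a point, or changing a corresponding point or a geodesic, modifies the result by loops of length at most $r$. Its class is therefore well defined. This construction is a homomorphism and it kills face boundaries, so it defines $\phi_n$.

The same construction in the other direction, with arcs of length at most $\delta/2$, shows that $\phi_n$ is onto. Both groups are isomorphic to $\mathbb Z^{2g}$, so $\phi_n$ is an isomorphism.

A curve with nonzero class has length $\ell\ge\delta$ in either space. It can be cut into at most $4\ell/\delta$ arcs as above, so both constructions multiply lengths by at most $1+4\varepsilon_n/\delta$. ∎

This proves the convergence in Theorem 1.1. For $g=1$, it also gives $\mathrm{sys}(Q_n)/\kappa_n\to\mathrm{sys}(\mathsf S_1)$.

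### 2.3 Checkpoints and gluing along geodesics

Say that a compact geodesic space *has checkpoints* if, for every $\delta>0$, there is a finite set $Z$ such that any two points at distance at least $\delta$ are joined by some geodesic meeting $Z$.

**Lemma 2.2.** *Almost surely, $\mathsf S_g$ has checkpoints.*

*Proof.* The set of geodesics of length $\delta$ in the Brownian sphere is compact. By (S4), some finite set meets all of them. Small balls of the Brownian plane can be coupled with balls of the sphere with probability close to one [CLG14, Theorem 1]. By scale invariance, the same property holds in every bounded subset of the plane.

Next consider a geodesic of length $\delta$ in a free quadrilateral. It contains a point at distance at least $\delta/10$ from the four corners. On the compact set of points at distance at least $\delta/20$ from the corners, the map of (S3) has finite fibers and is isometric on balls of some fixed radius. Our geodesic thus has a subsegment of fixed length that maps to a geodesic of the plane. Hence the free quadrilateral has checkpoints, and by (S3) so do all the pieces of $\mathsf S_g$.

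Let $k$ be the total number of sides of these pieces. The distance between $x,y\in\mathsf S_g$ is the infimum of the lengths of chains that alternate between geodesics in pieces and jumps across glued segments.

Suppose that two jumps of a chain start from the same side. The part of the chain between these two points has length at least their label difference, which is their distance along that side. We may therefore replace this part by a segment of the side. It follows that chains with at most $k$ jumps suffice, and by compactness the infimum is attained.

If $d(x,y)\ge\delta$, one of the at most $k+1$ links of an optimal chain has length at least $\delta/(k+1)$. It can be chosen to pass through a checkpoint of its piece. ∎

*Proof of Theorem 1.1.* Take $\delta=r/8$ and the associated set $Z$. Let $G$ be the finite metric graph on $Z$ with one geodesic edge for each pair of points at distance at most $4\delta$.

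Let $c$ be a shortest closed curve in a nonzero homology class. Cut it into arcs with lengths in $[\delta,2\delta]$. These arcs are geodesics, since replacing one of them by a geodesic does not change the class. Replace each arc by a geodesic through $Z$, and then replace the parts between consecutive chosen points of $Z$ by edges of $G$. Each replacement involves a loop of length at most $r$.

We obtain a closed path of $G$ that is homologous to $c$ and no longer than $c$. It decomposes into simple cycles of $G$. So $B(\mathsf S_g)$ is the convex hull of the points $[c']/|c'|$, where $c'$ ranges over these finitely many cycles. ∎

## 3. From the torus to the sphere

### 3.1 Embedded classes and the bijection

Let $\mathbf q$ be a quadrangulation of the torus with a marked face $f$. Let $\gamma$ be a primitive class, and $a(\gamma)$ the minimal length of a closed path in this class. We first choose a canonical shortest representative.

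Consider the cylinder that covers $\mathbf q$ and whose fundamental group is generated by $\gamma$. Looking in the direction of $\gamma$, let $T$ be the generating deck transformation that moves to the right. Let $f_j=T^jf_0$ be the lifts of $f$.

A *cut* is a set $U$ of faces that contains all faces far to the left and none far to the right. Its boundary $\partial U$ contains a simple cycle winding once. So the minimal perimeter of a cut is $a(\gamma)$, and the boundaries of minimal cuts are exactly the shortest cycles winding once. The inequality
$$|\partial(U\cap V)|+|\partial(U\cup V)|\le|\partial U|+|\partial V|\tag{3.1}$$
shows that minimal cuts are stable under union and intersection.

Let $U$ be the smallest minimal cut containing $\{f_j:j\le0\}$. It exists because only finitely many such cuts lie inside a given one. By minimality, $T^{-1}U\subset U$. Also $f_0\notin T^{-1}U$, since otherwise these two cuts would be equal.

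We say that $\gamma$ is *embedded* (for $f$) if $\partial U$ and $T^{-1}\partial U$ are disjoint. In this case $\partial U$ projects to a simple cycle of $\mathbf q$.

If $\gamma$ is not embedded, the projection of $\partial U$ splits at a vertex into two closed paths. Their classes are not parallel to $\gamma$, and their lengths add up to $a(\gamma)$. The vertices of $B(\mathbf q)$ come from simple cycles, which have primitive classes, so $\|\gamma\|=a(\gamma)$ for extremal $\gamma$. We conclude that
$$\text{extremal classes, and classes of length }\mathrm{sys}(\mathbf q),\text{ are embedded for every }f.\tag{3.2}$$

**Proposition 3.1.** *Let $a\ge2$ be even. The following two sets of unrooted objects are in bijection:*

- *triples $(\mathbf q,f,\gamma)$, where $\mathbf q$ is a bipartite quadrangulation of the torus with $n$ faces and $\gamma$ is embedded for $f$, with $a(\gamma)=a$;*
- *tuples $(\mathbf m,x,y,f,\tau)$, where $\mathbf m$ is a plane quadrangulation with $n$ faces, $x$ and $y$ are vertices with $d(x,y)>a$, $f$ is a face, and $\tau\in\{1,\dots,a/2\}$.*

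The proof consists of the next three lemmas.

### 3.2 From tori to annuli

A *tight annulus* of length $a$ is a quadrangulation of the annulus with a marked face $f$. Its left and right boundaries $c^-$ and $c^+$ are disjoint simple cycles of length $a$, and we require:

**(A1)** every closed path winding once has length at least $a$;

**(A2)** $c^+$ is the only cycle of length $a$ winding once that has $f$ on its left.

**Lemma 3.2.** *Triples $(\mathbf q,f,\gamma)$ with $\gamma$ embedded and $a(\gamma)=a$ correspond bijectively to tight annuli of length $a$ with a choice of gluing of $c^-$ to $c^+$. For even $a$, exactly $a/2$ of the $a$ gluings give a bipartite map. For odd $a$, none does.*

*Proof.* The faces of $U\setminus T^{-1}U$ form a tight annulus, by the choice of $U$.

Conversely, glue a tight annulus into a torus. The covering cylinder is a stack of copies of the annulus. Let $U_j$ be the union of the copies with index at most $j$.

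Let $V$ be a cut with $U_i\subset V\subset U_j$ and $j>i+1$. By (A1), $|\partial(V\cup U_{j-1})|\ge a$. Then (3.1) gives $|\partial(V\cap U_{j-1})|\le|\partial V|$. By induction on $j-i$, every cut has perimeter at least $a$.

Now let $V$ be a minimal cut containing $f_j$. Then $(V\cap U_j)\cup U_{j-1}$ is minimal, so it equals $U_j$ by (A2). Thus $V$ contains the whole $j$-th copy. It follows that $U_0$ is the canonical cut.

The statement on parity is immediate, since all faces have even degree. ∎

### 3.3 From annuli to digons

A *digon* of length $L$ is a quadrangulation $D$ of the disk with a simple boundary and a marked face $f$. Its boundary consists of two geodesics $(\mathrm l(t))_{0\le t\le L}$ and $(\mathrm r(t))_{0\le t\le L}$ with the same extremities, its left and right sides. We require:

**(D)** $\mathrm r$ is the only geodesic from $\mathrm r(0)$ to $\mathrm r(L)$ that has $f$ on its left.

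**Lemma 3.3.** *Gluing $\mathrm l(t)$ to $\mathrm r(t-a)$ for $a\le t\le L$ is a bijection from digons of length $L>a$ onto tight annuli of length $a$. The boundaries of the annulus are $c^-=\mathrm l[0,a]$ and $c^+=\mathrm r[L-a,L]$.*

*Proof.* We first construct the inverse. Lift a tight annulus to its universal cover, which is a strip, and let $\sigma$ be the deck transformation in the direction of the boundaries. We keep the notation $c^\pm$ for the lifted boundaries and $f$ for one lift of the marked face.

By (A1), a closed path winding $k$ times has length at least $ka$. So $c^-$ is a geodesic line in the strip, and
$$\lambda(v)=\min_{i\in\mathbb Z}\big(i+d(c^-(i),v)\big)$$
is well defined. This function is $1$-Lipschitz and satisfies $\lambda\circ\sigma=\lambda+a$.

Call a path *rising* if $\lambda$ increases by $1$ at each step, and parametrize it by $\lambda$. Both $c^-$ and $c^+$ are rising. Two rising paths can meet only at equal times, so their left and right envelopes are rising. Since the level sets of $\lambda$ are finite, there is a leftmost bi-infinite rising path $\Gamma$ among those having all the faces $\sigma^jf$, $j\ge0$, on their left.

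There is a rising path that follows $c^-$, crosses the strip, and then follows $c^+$. A suitable translate of it is a competitor in the definition of $\Gamma$. Hence $\Gamma$ coincides with $c^-$ near $-\infty$.

By definition, $\sigma\Gamma$ lies weakly to the left of $\Gamma$. The two paths differ, since otherwise $\Gamma$ would equal $c^-$. Hence $f$ lies between them. The region between them is disjoint from its translates, so it has finitely many faces. It is thus a finite chain of disks, each bounded by two rising paths.

A disk not containing $f$ could be removed from the left of $\Gamma$, contradicting the choice of $\Gamma$. So there is a single disk $D$. Shift $\lambda$ so that the sides of $D$ are parametrized by $[0,L]$. They are geodesics, and (D) follows from the choice of $\Gamma$.

Outside $(0,L)$ the paths $\Gamma$ and $\sigma\Gamma$ agree, so $\Gamma$ is periodic for $t\le0$ and for $t\ge L-a$. The first part lies on $c^-$. The second part projects to a cycle of length $a$ with $f$ on its left, so it lies on $c^+$ by (A2). As $c^-$ and $c^+$ are disjoint, we have $L>a$. The translates of $D$ tile the strip, and they are glued as in the statement.

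Conversely, glue a digon $D$ as in the statement. The two boundaries are simple and disjoint because $L>a$. The covering strip is made of copies $D_j$, $j\in\mathbb Z$.

The function equal to $ja+d_D(\mathrm r(0),\cdot)$ on $D_j$ is compatible with the gluings. It is $1$-Lipschitz, which gives (A1). It coincides with $\lambda$, because each vertex is reached from $c^-$ by a path along which it increases at unit speed.

Let $\Gamma'$ be a bi-infinite rising path with $\sigma^jf$ on its left. Taking envelopes with the two sides of $D_j$ gives a geodesic of $D_j$ with $\sigma^jf$ on its left. By (D), the whole of $D_j$ lies on the left of $\Gamma'$. Applied to periodic paths, this proves (A2). Applied to all $j\ge0$, it shows that the construction above recovers $D$. ∎

### 3.4 From digons to spheres

**Lemma 3.4.** *Gluing $\mathrm l(t)$ to $\mathrm r(t)$ for $0\le t\le L$ is a bijection from digons of length $L$ onto tuples $(\mathbf m,x,y,f)$ with $\mathbf m$ a plane quadrangulation and $d(x,y)=L$.*

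*Proof.* Given such a tuple, consider the universal cover of the sphere minus $\{x,y\}$, and add back these two points. Index the lifts $f_j$ of $f$ from left to right. Lifts of geodesics from $x$ to $y$ are stable under envelopes. Take the leftmost one that has all $f_j$, $j\le0$, on its left.

As before, $f_0$ lies between this path and its translate to the left. The two paths meet only at $x$ and $y$, since they are distinct lifts of a simple path. They bound a digon, and (D) holds by the choice of the path.

Conversely, glue the two sides of a digon. The function $d_D(\mathrm r(0),\cdot)$ passes to the quotient, so the seam is a geodesic of length $L$. The envelope argument at the end of the previous proof shows that the seam is the path just selected. ∎

This completes the proof of Proposition 3.1.

The objects in that proposition have no nontrivial automorphisms. Indeed, such an automorphism of a plane map fixes only two cells, and one of a toroidal map that fixes a face fixes no nonzero homology class. Passing to rooted maps therefore multiplies both counts by $4n$.

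Take $g=1$, and let $f$ be a uniform face of $Q_n$. Let $M_n$ be a uniform plane quadrangulation with $n$ faces, with two independent uniform vertices at distance $L_n$ and a uniform face. Let $D_n$ be the associated digon. For every nonnegative function $G$,
$$\mathbb E\sum_{\gamma\text{ embedded}}G(Q_n,f,\gamma)=\rho_n\,\mathbb E\sum_{\substack{a\text{ even}\\0<a<L_n}}\ \sum_{\tau=1}^{a/2}G(D_n,a,\tau),\qquad \rho_n=(n+2)^2\frac{|\mathbf Q_n^{[0]}|}{|\mathbf Q_n^{[1]}|},\tag{3.3}$$
where $(D_n,a,\tau)$ stands for the glued triple.

For example, take $n=2$ and $G=1$. The only torus has $8$ embedded classes. The $9$ rooted spheres have in total $8$ ordered pairs of vertices at distance $3$.

## 4. Scaling limit of the extremal classes

In this section $g=1$. By (1.1), $\rho_n\kappa_n^2\to32\sqrt{2/\pi}$. We have $L_n/\kappa_n\to\Delta$ in distribution, and all moments are bounded because those of the rescaled radius are [CS04]. So (3.3) gives, for bounded continuous $F$,
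$$\mathbb E\sum_{\gamma\text{ embedded}}F\Big(\frac{a(\gamma)}{\kappa_n}\Big)\longrightarrow8\sqrt{\frac2\pi}\int_0^\infty u\,\mathbb P(\Delta>u)F(u)\,\mathrm du.\tag{4.1}$$
By (3.2), every extremal class appears in this sum. It remains to show that most embedded classes are extremal, and that they remain so in the limit.

### 4.1 Wide digons

Let $\gamma$ be primitive, and choose $\gamma'$ such that $(\gamma,\gamma')$ is a basis of the integer homology. Let $w(\gamma)$ be the length of the interval
$$\{\omega(\gamma'):\ \omega\in B^*(\mathbf q),\ \omega(\gamma)=a(\gamma)\},$$
with $w(\gamma)=0$ if this set is empty. The class $\gamma$ is extremal if and only if $w(\gamma)>0$. Cutting $B^*(\mathbf q)$ into triangles gives
$$\mathrm{Vol}\,B^*(\mathbf q)=\tfrac12\sum_{\gamma\text{ extremal}}a(\gamma)\,w(\gamma).\tag{4.2}$$

Say that a digon is *$(m,\delta)$-wide* if
$$d_D(\mathrm r(t),\mathrm l(t'))\ge|t-t'|+\delta\qquad\text{for all }t,t'\in[m,L-m].$$

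**Lemma 4.1.** *Let $D$ be $(m,\delta)$-wide, with $m\ge0$ and $a+2m+\delta\le L$. Then $w(\gamma)\ge\delta$ for every triple $(\mathbf q,f,\gamma)$ obtained from $(D,a)$.*

*Proof.* Let $\varphi(t)=\min(\delta,(t-m)_+)$. Define $\mu$ on the boundary of $D$ by
$$\mu(\mathrm r(t))=t-\varphi(t),\qquad\mu(\mathrm l(t))=t-\varphi(t-a).$$
The two formulas agree for $t\le m$ and for $t\ge L-m$.

This function is $1$-Lipschitz along each side. For a pair $\mathrm r(t),\mathrm l(t')$ with $t,t'\in[m,L-m]$, the values differ by at most $|t-t'|+\delta$. For any other such pair, they differ by at most $|t-t'|$. So $\mu$ is $1$-Lipschitz for $d_D$, and it extends to a $1$-Lipschitz function on $D$.

The increments of $\mu$ agree on the edges $\mathrm l[t,t+1]$ and $\mathrm r[t-a,t-a+1]$ that are glued together. They equal $1$ along both $c^-$ and $c^+$. They therefore define a cocycle on $\mathbf q$, bounded by $1$, whose class $\omega_\delta\in B^*(\mathbf q)$ satisfies $\omega_\delta(\gamma)=a$.

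Replacing $\varphi$ by $0$ gives another such class $\omega_0$. Close up the path $\mathrm r[0,L-a]$ by an arc of the seam $c^+$. The resulting class $\gamma'$ forms a basis with $\gamma$, and $\omega_0(\gamma')-\omega_\delta(\gamma')=\delta$. ∎

**Lemma 4.2.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for large $n$, the digon $D_n$ is $(\varepsilon\kappa_n,\delta\kappa_n)$-wide with probability at least $1-\varepsilon$.*

*Proof.* We may assume that the rescaled map $M_n$ with its marked vertices $x_n,y_n$ converges almost surely to $(\mathsf S_0,x,y)$. The limit is a topological sphere, in which $x$ and $y$ are joined by a unique geodesic $\eta$ [LG10, Mie09]. It suffices to exclude, on almost every outcome, the following situation. Along a subsequence, $D_n$ contains a path from $\mathrm r(t)$ to $\mathrm l(t')$ of length $|t-t'|+o(\kappa_n)$, with $t,t'\in[\varepsilon\kappa_n,L_n-\varepsilon\kappa_n]$.

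Project such a path to $M_n$, and close it up by the part of the seam between times $t$ and $t'$. Every vertex $v$ of the resulting loop $z_n$ satisfies
$$d(x_n,v)+d(v,y_n)\le L_n+o(\kappa_n),\qquad \min\big(d(x_n,v),d(v,y_n)\big)\ge\varepsilon\kappa_n-o(\kappa_n).$$
So these loops accumulate only on the arc $\eta[\varepsilon,\Delta-\varepsilon]$.

The loop $z_n$ winds once around the sphere punctured at $x_n$ and $y_n$. Hence it meets every path from $x_n$ to $y_n$.

On the other hand, the complement of an arc in a sphere is connected. Some path from $x$ to $y$ thus stays at positive distance from $\eta[\varepsilon,\Delta-\varepsilon]$. Take finitely many closely spaced points along it, and join corresponding vertices of $M_n$ by geodesics. For large $n$ this gives a path from $x_n$ to $y_n$ that avoids $z_n$, a contradiction. ∎

### 4.2 Proof of Theorem 1.2

Call a class *$\varepsilon$-good* if $\varepsilon\kappa_n\le a(\gamma)\le\kappa_n/\varepsilon$ and $w(\gamma)\ge\varepsilon\kappa_n$. Good classes are extremal. Let $R_n^\varepsilon$ be the number of embedded classes that are not $\varepsilon$-good. We claim that
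$$\lim_{\varepsilon\to0}\limsup_{n\to\infty}\mathbb E[R_n^\varepsilon]=0.\tag{4.3}$$

Fix $\varepsilon'>0$, and take $\delta\le\varepsilon'$ given by Lemma 4.2 for $\varepsilon'$. Let $\varepsilon\le\delta$. By Lemma 4.1, a term of (3.3) can fail to be $\varepsilon$-good only in one of four cases:

- $D_n$ is not $(\varepsilon'\kappa_n,\delta\kappa_n)$-wide;
- $L_n>\kappa_n/\varepsilon$;
- $a<\varepsilon\kappa_n$;
- $a>L_n-3\varepsilon'\kappa_n$.

Since $\rho_n=O(\kappa_n^{-2})$ and $L_n/\kappa_n$ has bounded fourth moment, the total contribution of these cases is $O(\sqrt{\varepsilon'})$ as $n\to\infty$. This proves (4.3).

By (3.2) and (4.3), the limit (4.1) is unchanged if the sum is restricted to the extremal classes of $Q_n$.

Next, the number of $\varepsilon$-good classes is at most $\max(2,8\varepsilon^{-4})$. Indeed, if there are more than two, then two of them are linearly independent. This gives $\mathrm{Vol}\,B^*(Q_n)\le4\kappa_n^2/\varepsilon^2$, and the bound follows from (4.2). Together with (4.3), it shows that the numbers of extremal classes of $Q_n$ are uniformly integrable.

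Finally, work in the coupling of Theorem 1.1 and identify the homology groups. Fix $\varepsilon$ and an outcome, and consider the values of $n$ for which $R_n^\varepsilon=0$. The norms converge, so the extremal classes of these $Q_n$ lie in a fixed finite set.

Take a subsequence along which the set of extremal classes is a constant set $E$. The polygons $B^*(Q_n)/\kappa_n$ then have fixed side directions, and all their sides have lengths bounded below. Their limit $B^*(\mathsf S_1)$ has sides in exactly the same directions. So $E$ is the set of extremal classes of $\mathsf S_1$.

By (4.3), the maps $Q_n$ and the surface $\mathsf S_1$ therefore have the same extremal classes with probability tending to one. Their rescaled norms converge, and uniform integrability yields (1.2).

For $F=1$, the right-hand side of (1.2) equals $4\sqrt{2/\pi}\,\mathbb E[\Delta^2]$. This is $12$ by Lemma A.1. ∎

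### 4.3 Proof of Corollary 1.3

If $\mathrm{sys}(Q_n)\le u\kappa_n$, then by (3.2) at least two embedded classes have length at most $u\kappa_n$. By (4.1), the mean number of such classes is at most $4\sqrt{2/\pi}\,u^2+o(1)$. Lemma 2.1 and the continuity of this bound in $u$ give the upper bound.

For the lower bound, let $\gamma$ be extremal, and take the difference of the two endpoints of the corresponding side of $B^*$. This is an element of $2B^*$. It vanishes on $\gamma$ and takes the value $\pm w(\gamma)$ on $\gamma'$. So every closed path whose class is not a multiple of $\gamma$ has length at least $w(\gamma)/2$.

It follows that at most two classes satisfy both $a(\gamma)\le u\kappa_n$ and $w(\gamma)>2u\kappa_n$. If one exists, then $\mathrm{sys}(Q_n)\le u\kappa_n$.

Fix $\varepsilon>0$, and take $\delta\le\varepsilon$ as in Lemma 4.2. Let $u<\delta/2$. By (3.3) and Lemma 4.1, the lower limit of the mean number of such classes is at least
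$$4\sqrt{2/\pi}\,u^2\big(1-\varepsilon-\mathbb P(\Delta\le4\varepsilon)\big).$$
Divide by two, and let $n\to\infty$, then $u\to0$, then $\varepsilon\to0$. ∎

## 5. The volume of the dual ball

We return to an arbitrary genus $g\ge1$, and count the points of $B^*(Q_n)$ in the lattice $2H^1(Q_n,\mathbb Z)$. Let $I_n$ be the number of such points in the interior, and $C_n$ the number in the closed polytope.

### 5.1 Encoding with multivalued labels

Let $\mathbf U_n$ be the set of rooted one-face maps of genus $g$ with $n$ edges, equipped with an antisymmetric function from oriented edges to $\{-1,0,1\}$. We call its values *increments*, and we do not require them to sum to zero along cycles. Let $\mathbf U_n^{\mathrm{ev}}$ be the subset where the sum along every cycle is even.

The contour of the unique face uses each edge once in each direction. So the increments define labels on the corners of this face, up to a constant. We can therefore perform the construction of [CMS09], which joins each corner to the next corner with a smaller label, or to a new vertex $v$ if there is none.

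The result is a quadrangulation $\mathbf q$ pointed at $v$, together with a cocycle $\theta$ with values $\pm1$. Its class $\omega$ belongs to $B^*(\mathbf q)$. Starting from $\mathbf U_n^{\mathrm{ev}}$, the map $\mathbf q$ is bipartite and $\omega$ is even. As usual, each element gives two rootings of $\mathbf q$.

**Lemma 5.1.** *This construction injects $\mathbf U_n^{\mathrm{ev}}\times\{1,2\}$ into the set of triples $(\mathbf q,v,\omega)$ with $\mathbf q\in\mathbf Q_n^{[g]}$ and $\omega\in B^*(\mathbf q)\cap2H^1(\mathbf q,\mathbb Z)$. The image contains every such triple with $\omega$ in the interior of $B^*(\mathbf q)$.*

*Proof.* Given a triple, choose a cocycle $\theta_0$ with even values representing $\omega$. Let $p(u)$ be the minimum of $|\pi|-\theta_0(\pi)$ over paths $\pi$ from $v$ to $u$. It is finite because $\omega\in B^*$.

The cocycle $\theta=\theta_0+\mathrm dp$ is bounded by $1$ and takes odd values. It is the only cocycle in the class $\omega$ with values $\pm1$ for which every vertex is reached from $v$ by a path with increments $+1$.

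The cocycle produced by the construction has this property. The one-face map is recovered from $(\mathbf q,\theta)$ by Schaeffer's local rule, which draws one edge in each face. This proves injectivity.

Now let $\omega$ be interior. Then no closed path has all its increments equal to $+1$. In particular, $v$ is the only vertex with no incoming edge of increment $+1$.

Apply Schaeffer's rule. The proof in [CMS09, Section 3] that the result is a one-face map uses global labels only to rule out cycles in an auxiliary dual graph. Along such a cycle, the vertices on one side form a closed walk with increments $0$ or $-1$. In our situation all these increments must vanish. So the cycle encircles a single vertex, which is a local minimum and hence equals $v$, exactly as in that proof.

The remaining step of [CMS09], that the closure recovers $\mathbf q$, takes place inside the unique face. Labels are single-valued there, so it applies without change. ∎

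### 5.2 Proof of Theorem 1.4

We use the structure theorem of Chapuy [Cha10]. All but a vanishing proportion of one-face maps of genus $g$ are obtained, each in $2^gg!$ ways, by merging $g$ disjoint triples of vertices in a plane tree with $n$ edges. All but a vanishing proportion of trees with $g$ triples arise in this way. The merging cuts the contour into a bounded number of intervals and permutes them. This has three consequences.

First,
$$|\mathbf U_n|\sim\frac{12^n\,n^{3g-3/2}}{\sqrt\pi\,12^g\,g!}.$$

Second, the girth of a uniform one-face map tends to infinity in probability. Given the map, the probability that all cycles have even sum is $4^{-g}\sum_z(-1/3)^{|z|}$, where $z$ ranges over the $4^g$ cycles modulo $2$ and $|z|$ is the number of edges of $z$. Hence $|\mathbf U_n^{\mathrm{ev}}|\sim4^{-g}|\mathbf U_n|$.

Third, the range of the corner labels is at most a constant times the range of the labels in a uniform labeled tree. Divided by $\kappa_n$, it is tight [CS04]. The diameter of $\mathbf q$ is at most twice this range plus two, since every vertex is joined to $v$ by a path with decreasing labels. So the rescaled diameter is tight for a uniform element of $\mathbf U_n^{\mathrm{ev}}$.

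Set
$$u_n=\frac{2\,|\mathbf U_n^{\mathrm{ev}}|}{(n+2-2g)\,|\mathbf Q_n^{[g]}|}.$$
By (1.1), $4^g\kappa_n^{-2g}u_n$ converges to the constant in Theorem 1.4. By Lemma 5.1 and the third point, for every $\varepsilon>0$ there is $K$ such that, for large $n$,
$$\mathbb E[I_n]\le u_n,\qquad(1-\varepsilon)\,u_n\le\mathbb E\big[C_n\,\mathbf 1_{\{\mathrm{diam}(Q_n)\le K\kappa_n\}}\big].\tag{5.1}$$

In the coupling of Theorem 1.1, both $4^g\kappa_n^{-2g}I_n$ and $4^g\kappa_n^{-2g}C_n$ converge almost surely to $\mathrm{Vol}\,B^*(\mathsf S_g)$. Fatou's lemma and the first inequality of (5.1) give the upper bound in the theorem.

For the lower bound, recall that homology is generated by loops of length at most $2\,\mathrm{diam}(Q_n)+1$. A class $\omega$ is determined by its values on $2g$ independent such loops. Hence $C_n\le(4\,\mathrm{diam}(Q_n)+3)^{2g}$, and the rescaled variable in the second inequality of (5.1) is bounded. Letting $n\to\infty$ and then $\varepsilon\to0$ concludes the proof. ∎

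## Appendix A. The second moment of the two-point distance

**Lemma A.1.** *We have $\mathbb E[\Delta^2]=3\sqrt{\pi/2}$.*

*Proof.* Let $\mathbb N_0$ be the excursion measure of the Brownian snake, $\varsigma$ the duration and $W_*$ the minimal label. The density of $\varsigma$ is $(2\sqrt{2\pi s^3})^{-1}$. By scaling and re-rooting invariance [LG10], given $\varsigma=s$, the variable $-W_*$ is distributed as $s^{1/4}\Delta$.

Delmas's formula [Del03] reads
$$\mathbb N_0\big(e^{-\lambda\varsigma}\,\mathbf 1_{\{W_*\le-r\}}\big)=\frac{3\alpha^2}{2\sinh^2(\alpha r)},\qquad\alpha=(2\lambda)^{1/4}.$$
As $\varepsilon\to0$, the integral of the right-hand side against $2r\,\mathrm dr$ over $(\varepsilon,\infty)$ equals $-3\log(\alpha\varepsilon)+\text{const}+o(1)$. Hence, for $0<\lambda<\mu$,
$$\mathbb N_0\big((e^{-\lambda\varsigma}-e^{-\mu\varsigma})\,W_*^2\big)=\tfrac34\log\frac\mu\lambda.$$
Conditioning on $\varsigma$, the left-hand side also equals $\dfrac{\mathbb E[\Delta^2]}{2\sqrt{2\pi}}\log\dfrac\mu\lambda$. The result follows. ∎

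## References

[Ban88] V. Bangert. Mather sets for twist maps and geodesics on tori. *Dynamics Reported* 1, 1988.

[BC86] E. A. Bender and E. R. Canfield. The asymptotic number of rooted maps on a surface. *J. Combin. Theory Ser. A* 43, 1986.

[Bet12] J. Bettinelli. The topology of scaling limits of positive genus random quadrangulations. *Ann. Probab.* 40, 2012.

[BG08] J. Bouttier and E. Guitter. Statistics of geodesics in large quadrangulations. *J. Phys. A* 41, 2008.

[BG14] J. Bouttier and E. Guitter. On irreducible maps and slices. *Combin. Probab. Comput.* 23, 2014.

[BGM22] J. Bouttier, E. Guitter and G. Miermont. Bijective enumeration of planar bipartite maps with three tight boundaries, or how to slice pairs of pants. *Ann. H. Lebesgue* 5, 2022.

[BL25] T. Budd and T. Lions. The tight length spectrum of large-genus random hyperbolic surfaces with many cusps. Preprint, 2025.

[BM22] J. Bettinelli and G. Miermont. Compact Brownian surfaces II. Orientable surfaces. arXiv:2212.12511.

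[Bur92] D. Burago. Periodic metrics. *Adv. Soviet Math.* 9, 1992.

[CD16] M. Cossarini and P. Dehornoy. Intersection norms on surfaces and Birkhoff cross sections. Preprint, 2016.

[Cha10] G. Chapuy. The structure of unicellular maps, and a connection between maps of positive genus and planar labelled trees. *Probab. Theory Related Fields* 147, 2010.

[CLG14] N. Curien and J.-F. Le Gall. The Brownian plane. *J. Theoret. Probab.* 27, 2014.

[CMS09] G. Chapuy, M. Marcus and G. Schaeffer. A bijection for rooted maps on orientable surfaces. *SIAM J. Discrete Math.* 23, 2009.

[CS04] P. Chassaing and G. Schaeffer. Random planar lattices and integrated superBrownian excursion. *Probab. Theory Related Fields* 128, 2004.

[Del03] J.-F. Delmas. Computation of moments for the length of the one dimensional ISE support. *Electron. J. Probab.* 8, 2003.

[Gui10] E. Guitter. Distance statistics in large toroidal maps. *J. Stat. Mech.*, 2010.

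[LG10] J.-F. Le Gall. Geodesics in large planar maps and in the Brownian map. *Acta Math.* 205, 2010.

[LG13] J.-F. Le Gall. Uniqueness and universality of the Brownian map. *Ann. Probab.* 41, 2013.

[Mas97] D. Massart. Stable norms of surfaces: local structure of the unit ball at rational directions. *Geom. Funct. Anal.* 7, 1997.

[Mie09] G. Miermont. Tessellations of random maps of arbitrary genus. *Ann. Sci. Éc. Norm. Supér.* 42, 2009.

[Mie13] G. Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. *Acta Math.* 210, 2013.

[Mir07] M. Mirzakhani. Simple geodesics and Weil–Petersson volumes of moduli spaces of bordered Riemann surfaces. *Invent. Math.* 167, 2007.

[MQ20] J. Miller and W. Qian. Geodesics in the Brownian map: strong confluence and geometric structure. arXiv:2008.02242.

[Sch93] A. Schrijver. Graphs on the torus and geometry of numbers. *J. Combin. Theory Ser. B* 58, 1993.

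[SW01] C. Sormani and G. Wei. Hausdorff convergence and universal covers. *Trans. Amer. Math. Soc.* 353, 2001.
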